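\documentclass[11pt,letterpaper]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bits}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Lthree}{\mathrm{L}_3}
\newcommand{\CONV}{\textsc{Conv}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Exp}{\operatorname{\mathbb{E}}}
\newcommand{\smallheadline}[1]{\medskip\textbf{#1.}}

\begin{document}

\title{Depth-Three Formulas of Subexponential Size for\\ Linear-Size Circuits of Any Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We show that Valiant's reduction from linear-size circuits to subexponential-size depth-3 circuits does not need the assumption of logarithmic depth.
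  Specifically, every circuit with $n$ inputs and $s \ge n$ gates of fan-in two has an equivalent depth-3 formula of size $2^{O(s/\log^* s)}$.
  The best previous exponent for unrestricted depth was about $s/3.9$, and deleting wires is known to be insufficient.
  Our formula guesses linear combinations of wire values instead.
  The method gives the following further results:
  \begin{enumerate}
    \item
      Size $2^{o(s)}$ suffices even if the $s$ gates include AND and OR gates of unbounded fan-in, so that there may be quadratically many wires.
    \item
      A depth-3 lower bound of $2^{\Omega(n)}$ implies a lower bound of $\Omega(n \log^* n)$ for general circuits.
    \item
      Over every field, a matrix computed by a linear circuit of size $O(n)$ and any depth drops to rank $o(n)$ after $o(n)$ changes in each row.
    \item
      The $t$-fold convolution form has depth-3 formulas of size $2^{O(n^{1-c})}$, where $c>0$ does not depend on $t$.
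  \end{enumerate}
\end{abstract}

\section{Introduction}

This paper is about how much of general circuit complexity is captured by circuits of depth three.
We begin with what is known about depth-3 lower bounds, and with the reduction that is the main reason for seeking strong ones.

\subsection{Depth-3 Circuits}

A depth-3 formula is an OR of CNF formulas.
We write $\Lthree(f)$ for the least total number of clauses in such a formula for $f$.
For four decades the best depth-3 lower bound for an explicit function was $2^{\Omega(\sqrt n)}$ \cite{Has86}.
This is tight for parity, and by a recent construction also for majority \cite{LR26}.
OpenAI \cite{Ope26a} obtained $2^{\omega(\sqrt n)}$, and the current record is the bound $2^{\Omega(\sqrt{n\log n})}$ of Li and Zhong \cite{LZ26}.
A \emph{strongly exponential} bound, $2^{\Omega(n)}$, remains open.

Hirahara \cite{Hir17} showed that such questions are really about approximation by a single CNF formula.
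Let
\[
  D(f) := \min_{\mu}\ \max_{\phi}\ \Pr_{x\sim\mu}[\phi(x)=1] \,/\, |\phi| ,
\]
where $\mu$ ranges over distributions on $f^{-1}(1)$, $\phi$ ranges over CNF formulas with $\phi^{-1}(1)\subseteq f^{-1}(1)$, and $|\phi|$ is the number of clauses.
His duality theorem states that $1/D(f) \le \Lthree(f) \le (1+n\ln 2)/D(f)$ for nonconstant $f$.

\subsection{Depth Reduction}

Much of the interest in strongly exponential bounds comes from the following theorem.
\begin{theorem*}[Valiant \cite{Val77,Val83}]
  A function computed by a fan-in-two circuit of size $O(n)$ and depth $O(\log n)$ has a depth-3 formula of size $2^{O(n/\log\log n)}$.
\end{theorem*}
The proof deletes $O(n/\log\log n)$ wires so that every gate depends on few inputs.
The formula guesses the values of the deleted wires and checks each guess.

This argument does not extend to larger depth, because there are sparse graphs that resist the deletion of any small set of edges \cite{EGS75,Sch83,Kla94}.
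Golovnev, Kulikov and Williams \cite{GKW21} conclude from these examples that a reduction for unrestricted circuits cannot be purely graph-theoretic.
By using the functions at the gates, they show that every circuit of size $s$ is an OR of $2^{\lceil s/3.9\rceil}$ CNF formulas of width $16$.
To our knowledge, this is the best published exponent for unrestricted depth.
It says nothing once $s \ge 3.9n$.
In particular, no depth-3 lower bound was known to imply a superlinear lower bound for general circuits.

\subsection{Main Theorem}

We make the exponent sublinear at every depth.
\begin{theorem}[informal]
  \label{thm:main_informal}
  If $f\colon\bits^n\to\bits$ has a circuit with $s\ge n$ gates of fan-in two, then
  $\Lthree(f)\le 2^{O(s/\log^* s)}$.
\end{theorem}
\begin{corollary}
  \label{cor:lower}
  If $\Lthree(f) \ge 2^{\omega(n/\log^* n)}$, then $f$ has no circuits of size $O(n)$.
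  If $\Lthree(f)\ge 2^{\Omega(n)}$, then $f$ requires circuits of size $\Omega(n\log^* n)$.
\end{corollary}
By duality, a superlinear circuit lower bound thus follows from a single distribution on which every CNF formula with one-sided error has acceptance probability at most $2^{-\omega(n/\log^* n)}$ times its size.
We stress that we prove the reduction and not a new lower bound.
For circuits of logarithmic depth, Valiant's bound remains better than ours, both in size and in clause width.

The proof has two steps.
First, deleting few wires arranges any circuit into $L$ layers of blocks.
The blocks are tiny compared with the layers, but a block may still depend on almost every input.
Second, we place the blocks at random points of a hypercube $\bits^D$.
The wires then form translations of the hypercube, and a translation is the sum of a matrix of low rank and a matrix that connects only \emph{nearby} points.
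The formula guesses the low-rank part.
Each block can now recover its incoming wires from the guess and from the wires that leave nearby blocks, although those wires were meant for other blocks.
After $L$ layers, a block depends only on the inputs in a Hamming ball of small measure.

\smallheadline{Related Work on Coding Wires}
The first step uses Valiant's classification of wires by scale \cite{Val77,EGS75}.
Choosing among $\log^* s$ widely separated scales is an idea of Paul, Pippenger, Szemer\'edi and Trotter \cite{PPST83}, who applied it to the graphs of multitape machines.
The second step is a form of index coding \cite{BBJK11}.
That sums of bits can beat routing for shifts and permutations goes back to Pudl\'ak, R\"odl and Sgall \cite{PRS97}.
Our decomposition of a translation uses the interpolation on a window of Hamming weights from Alman and Williams \cite{AW17}; see also Dvir and Edelman \cite{DE19}.
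The point we add is that the sparse part of this decomposition is local in a metric, so it can be applied at every layer of a circuit.

The recently announced subexponential algorithms for 3-SAT \cite{Ope26b,Cla26} also overcome expansion by algebraic means.
We know them only from later accounts and use none of their results, but they may share ingredients with our second step.

\subsection{Gates of Unbounded Fan-In}

When AND and OR gates have unbounded fan-in, a circuit with $s$ gates can have $\Omega(s^2)$ wires.
The reduction survives with almost the same exponent.
\begin{theorem}[informal]
  \label{thm:unbounded_informal}
  If $f$ has a circuit of any depth with $s\ge n$ gates, each of which is an AND or OR of unbounded fan-in or a gate of fan-in at most two, then
  $\Lthree(f)\le 2^{O(s \log(\log^* s)/\log^* s)}$.
\end{theorem}
The proof combines Schuler's width reduction \cite{Sch05,CIP06} with a choice of scale that depends on the input.

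\subsection{Matrix Rigidity}

Valiant \cite{Val77} introduced rigidity in order to prove lower bounds for linear circuits of logarithmic depth.
For unrestricted depth, it was known that a matrix over $\F_2$ with a linear circuit of size $s$ drops to rank $s/4$ after $16$ changes per row \cite{GKW21}.
Here too the linear term can be removed, at the price of more changes.
\begin{theorem}[informal]
  \label{thm:rigidity_informal}
  Fix $\epsilon>0$ and any field.
  If $\epsilon n^2$ entries of an $n\times n$ matrix must be changed to bring its rank down to $\epsilon n$, then every linear circuit for it has size $\Omega(n\log^* n)$.
\end{theorem}

\subsection{Convolution}

Goldreich and Wigderson \cite{GW13} proposed multilinear forms as candidates for strongly exponential depth-3 lower bounds.
Their general upper bound for $t$-linear forms has an exponent of order $n^{t/(t+1)}$, and they conjectured that some explicit forms meet it.
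A natural family to try is
\[
  \CONV_{t,n}(x^1,\dots,x^t,z) := \sum_{0\le i_1,\dots,i_t<n} x^1_{i_1}\cdots x^t_{i_t}\, z_{i_1+\dots+i_t} \pmod 2 .
\]
The case $t=2$ is the function of Goldreich and Tal \cite{GT18}, one of those for which the record of \cite{LZ26} holds.
We show that the exponent of this family stays bounded away from $1$.
\begin{theorem}
  \label{thm:conv}
  There is a constant $c>0$ such that $\Lthree(\CONV_{t,n})\le 2^{O(n^{1-c})}$ for all $2 \le t\le n^c$.
\end{theorem}

\subsection{Preliminaries and Notations}

Logarithms are to base two, and $\log^* s$ is the number of times the logarithm must be applied to $s$ to reach a value at most $1$.
In asymptotic statements we assume that the size parameter exceeds a suitable absolute constant.
A function of $k$ variables has a CNF formula with at most $2^k$ clauses, and $\Lthree(f\vee g)\le\Lthree(f)+\Lthree(g)$.
We use Hoeffding's inequality: a sum of $m \ge 1$ fair bits exceeds $m/2$ by at least $\lambda$ with probability at most $e^{-2\lambda^2/m}$, and likewise in the other direction.

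We work with circuits whose gates may have many outputs.
\begin{definition}
  A \emph{network} over a field $\F$ is a directed acyclic multigraph whose edges are called \emph{wires}.
  \begin{itemize}
    \item
      Some nodes of in-degree zero are \emph{variable nodes}, one for each of $x_1,\dots,x_n$.
      The \emph{view} of a variable node is its variable.
      The view of any other node is the tuple of values on the wires entering it.
    \item
      Each wire $e$ has an arbitrary function $g_e$, and it carries $g_e$ of the view of its tail.
      For each $x\in\F^n$ these equations have a unique solution, which we denote by $(w_e(x))_e$.
    \item
      The \emph{degree} of a node is the number of wires incident to it.
      The \emph{depth} is the largest number of wires on a path.
      A \emph{sink} is a non-variable node with no outgoing wire.
    \item
      A \emph{Boolean network} $N$ is a network over $\F_2$ together with \emph{tests}, each a predicate on the view of one node.
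      It accepts $x$ if all tests hold, and $\Lthree(N)$ refers to the function so defined.
  \end{itemize}
\end{definition}

\subsection{Organization}

Section~\ref{sec:local} proves the localization lemma, which is the second step above.
Section~\ref{sec:depth} supplies the first step and proves Theorem~\ref{thm:main_informal}.
Theorems~\ref{thm:unbounded_informal}, \ref{thm:rigidity_informal} and \ref{thm:conv} are proved in Sections~\ref{sec:unbounded}, \ref{sec:rigidity} and \ref{sec:conv}.
Section~\ref{sec:conclusions} lists open problems.

\section{Proof of Localization} \label{sec:local}

In this section we show that, given a short hint, every wire of a shallow network of small degree can be recovered from few inputs.
We start with a single translation.
For $u\in\bits^D$, let $T_u$ be the $2^D\times 2^D$ matrix with $(T_u w)(q)=w(q\oplus u)$ for every vector $w$ indexed by $\bits^D$.

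\begin{lemma}
  \label{lemma:shift}
  Let $\F$ be a field, $u\in\bits^D$, and $r\ge0$ an integer.
  There is a matrix $S_u$ over $\F$ such that $S_u(q,p)=0$ whenever $p$ and $q$ are at Hamming distance more than $r$, and
  \[
    \rank(T_u-S_u)\le 2\exp\left(-\frac{(r+1)^2}{2D}\right)\cdot 2^D .
  \]
\end{lemma}
\begin{proof}
  The rank of an integer matrix over any field is at most its rank over $\mathbb Q$.
  It therefore suffices to construct an integer matrix and to bound the rank over $\mathbb Q$.
  For $u=0$ take $S_u=I$.
  Otherwise let $U$ be the support of $u$, and let $m:=|U|$.

  Let $N_i:=I-T_{e_i}$, where $e_i$ is the $i$th unit vector, and define
  \[
    E_j:=\sum_{J\subseteq U,\ |J|=j}\ \prod_{i\in J}N_i .
  \]
  This is an integer matrix supported on pairs at distance at most $j$.
  The characters $\chi_\xi(q):=(-1)^{\langle \xi,q\rangle}$ form a basis, and $N_i\chi_\xi=2\xi_i\chi_\xi$.
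  Writing $k:=\sum_{i\in U}\xi_i$, we get
  \[
    T_u\chi_\xi=(-1)^k\chi_\xi, \qquad E_j\chi_\xi=2^j\binom kj\chi_\xi .
  \]
  Let $a:=\lceil (m-r)/2\rceil$.
  For $a\le k\le a+r$, the binomial theorem and Vandermonde's identity give
  \[
    (-1)^{k-a}=\sum_{l=0}^r(-2)^l\binom{k-a}{l}
    =\sum_{l=0}^r(-2)^l\sum_{j=0}^l\binom kj\binom{-a}{l-j}.
  \]
  Hence $(-1)^k=\sum_{j=0}^r\gamma_j 2^j\binom kj$ on this window, where
  \[
    \gamma_j:=(-1)^a\sum_{l=j}^r(-1)^l\,2^{l-j}\binom{-a}{l-j}
  \]
  is an integer.
  Set $S_u:=\sum_{j=0}^r\gamma_jE_j$.
  Then $T_u-S_u$ annihilates every $\chi_\xi$ with $a\le k\le a+r$.
  Every other $\xi$ has $|k-m/2|\ge (r+1)/2$.
  By Hoeffding's inequality, the fraction of such $\xi$ is at most $2\exp(-(r+1)^2/(2m))$, and $m\le D$.
\end{proof}

The next lemma is our main tool.

\begin{lemma}[Localization]
  \label{lemma:local}
  Consider a network over $\F$ with at most $W$ variables, at most $W$ wires, depth at most $L$ and degree at most $b$, where $L,b\ge1$.
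  Let $D$ be a positive integer with
  \begin{equation}
    \label{eq:hypothesis}
    2bL\cdot16^D\le W,
  \end{equation}
  and let $\delta:=\exp(-D/(32L^2))$.
  Then there are a position $p(v)\in\bits^D$ for each node $v$, a set $X_q$ of at most $4\delta W$ variables for each $q\in\bits^D$, an integer $h\le 8\delta W$, and a function $y_e(x,\eta)$ of $x\in\F^n$ and $\eta\in\F^h$ for each wire $e$, such that the following hold.
  \begin{enumerate}
    \item
      If $e$ enters $v$, then $y_e$ depends on $x$ only through $X_{p(v)}$.
      If $v$ is a variable node, then its variable is in $X_{p(v)}$.
    \item
      There is a hint $\eta(x)$, linear in $x$ and the wire values $w_e(x)$, such that $y_e(x,\eta(x))=w_e(x)$ for all $e$ and $x$.
    \item
      Each $y_e$ is a composition of wire functions and linear maps.
      The linear maps, the positions and the sets $X_q$ depend only on the graph, $L$, $D$ and $\F$.
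  \end{enumerate}
\end{lemma}
\begin{proof}
  Give each variable node one more wire, carrying its variable to a new sink.
  Now there are at most $2W$ wires, the degree is at most $2b$, and the depth is still at most $L$.
  The \emph{level} of a node is the length of a longest path ending in it.
  For $1\le\ell\le L$, let $\mathcal E_\ell$ be the set of wires whose head has level $\ell$.
  Their tails have smaller level.

  \smallheadline{Positions}
  Choose the positions independently and uniformly.
  Let $n_\ell(p,q)$ count the wires of $\mathcal E_\ell$ that go from position $p$ to position $q$, and let $m_\ell:=\max_{p,q}n_\ell(p,q)$.
  Each $n_\ell(p,q)$ has mean $|\mathcal E_\ell|/4^D$.

  Expand $\sum_{p,q}\operatorname{Var}[n_\ell(p,q)]$ as a sum over ordered pairs of wires.
  A pair with no common endpoint contributes $0$.
  Any other pair contributes at most the probability that both wires get the same $(p,q)$, which is at most $1$.
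  A wire shares an endpoint with at most $4b$ wires, so the sum is at most $4b|\mathcal E_\ell|$.
  The largest deviation from the mean is at most the Euclidean norm of all the deviations.
  Thus $\Exp[m_\ell]\le|\mathcal E_\ell|/4^D+\sqrt{4b|\mathcal E_\ell|}$.
  Let $W':=4^D\sum_\ell m_\ell$.
  By the Cauchy--Schwarz inequality and \eqref{eq:hypothesis},
  \[
    \Exp[W']\le 2W+4^D\sqrt{8bLW}\le 4W .
  \]
  Fix positions for which $W'\le4W$.

  \smallheadline{The Hint}
  Number the wires of $\mathcal E_\ell$ from $p$ to $q$, for each $\ell$, $p$ and $q$.
  A \emph{bundle} is a triple $\beta=(\ell,u,j)$ with $u\in\bits^D$ and $1\le j\le m_\ell$.
  Let $e_\beta(p)$ be the $j$th wire of $\mathcal E_\ell$ from $p$ to $p\oplus u$, if there is one.
  Every wire is $e_\beta(p)$ for exactly one pair $(\beta,p)$, and there are $W'/2^D$ bundles.
  Let $w_\beta$ be the vector whose entry at $p$ is the value of $e_\beta(p)$, or $0$ if that wire does not exist.

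  Let $r:=\lfloor D/(4L)\rfloor$, so that $r+1>D/(4L)$.
  By Lemma~\ref{lemma:shift}, we can write $T_u=S_u+A_uB_u$, where $B_u$ has at most $2\delta\cdot2^D$ rows.
  The hint $\eta(x)$ is the list of the vectors $B_uw_\beta$ over all bundles $\beta=(\ell,u,j)$.
  Its length is $h\le2\delta W'\le8\delta W$.

  \smallheadline{Decoding}
  Let $\eta=(\eta_\beta)_\beta\in\F^h$ be arbitrary.
  We define $y_e$ by induction on the level of the head of $e$.
  The \emph{local view} of a node is its variable if it is a variable node, and otherwise the tuple of the values $y_e$ on the wires entering it.
  Let $z_e$ be $g_e$ applied to the local view of the tail of $e$.
  If $e$ belongs to the bundle $\beta=(\ell,u,j)$ and its head has position $q$, define
  \begin{equation}
    \label{eq:decode}
    y_e:=(A_u\eta_\beta)(q)+\sum_{p}S_u(q,p)\,z_{e_\beta(p)},
  \end{equation}
  omitting the wires that do not exist.
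  All tails in the bundle have level less than $\ell$, so this is well defined.
  Item 3 is clear from \eqref{eq:decode}.

  Suppose that $\eta=\eta(x)$.
  By induction, $z_{e_\beta(p)}=w_\beta(p)$ for all wires of the bundle.
  Then \eqref{eq:decode} gives
  \[
    y_e=\bigl((A_uB_u+S_u)w_\beta\bigr)(q)=w_\beta(q\oplus u)=w_e(x),
  \]
  which is item 2.

  For item 1, observe that \eqref{eq:decode} uses only tails whose position is within distance $r$ of $q$.
  By induction, the local view of a node $v$ of level $\ell$ depends only on $\eta$ and on variables placed within distance $\ell r$ of $p(v)$.
  Let $X_q$ consist of the variables placed within distance $Lr\le D/4$ of $q$.
  At most $2^D\sum_\ell m_\ell=W'/2^D$ wires leave any one position.
  Every variable node has an outgoing wire, so a position holds at most $W'/2^D$ variables.
  A ball of radius $D/4$ has at most $e^{-D/8}2^D\le\delta2^D$ points by Hoeffding's inequality.
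  Hence $|X_q|\le\delta W'\le4\delta W$.
\end{proof}

A coordinate of the hint may depend on the whole input, so a short clause cannot check it.
This is not an obstacle, because it is enough to check that the two ends of each wire agree.

\begin{corollary}
  \label{cor:formula}
  If a Boolean network $N$ satisfies the hypotheses of Lemma~\ref{lemma:local}, then $\Lthree(N)\le\sqrt W\cdot2^{16\delta W}$.
\end{corollary}
\begin{proof}
  Define local views and the values $z_e$ from the functions $y_e$ as above.
  For $\eta\in\F_2^h$, let $\phi_\eta(x)$ state that $y_e(x,\eta)=z_e(x,\eta)$ for every wire $e$, and that every test holds on the local view of its node.

  If $\phi_\eta(x)=1$, then the values $y_e$ solve the wire equations.
  They are therefore the true values, and $N$ accepts $x$.
  Conversely, if $N$ accepts $x$, then $\phi_{\eta(x)}(x)=1$ by item 2.
  So $N$ computes $\bigvee_\eta\phi_\eta$.

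  By item 1, the condition for a wire from position $p$ to position $q$ depends only on $X_p\cup X_q$, and a test at position $p$ depends only on $X_p$.
  Thus $\phi_\eta$ is an AND of at most $4^D\le\sqrt W$ functions of at most $8\delta W$ variables each.
  There are at most $2^{8\delta W}$ choices of $\eta$.
\end{proof}

\section{Circuits of Arbitrary Depth} \label{sec:depth}

Lemma~\ref{lemma:local} allows any number of layers, provided that the nodes are exponentially small in a power of that number.
We now find many disjoint sets of wires, the deletion of any one of which creates this situation.

To \emph{merge} a set of non-variable nodes is to replace it by one node, keeping the wires that enter or leave the set.
Suppose that the resulting graph is acyclic.
The view of the new node determines the views of its members, so the members' outgoing wires and tests can be attached to it.
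The values on the remaining wires do not change, nor does the set of accepted inputs.

\begin{lemma}
  \label{lemma:flatten}
  Let $W$ be sufficiently large, and let $K$ be an integer with $1\le K\le\frac12\log^*W$.
  Let $G$ be the graph of a network with at most $W$ variables, at most $W$ wires and degree at most $W^{2/3}$.
  There are pairwise disjoint sets of wires $F_1,\dots,F_K$, none containing a wire that enters a sink of $G$, with the following property.
  For each $i$, nodes of $G-F_i$ can be merged so that the hypotheses of Lemma~\ref{lemma:local} hold with $\delta\le e^{-K}$.
\end{lemma}
\begin{proof}
  Let $a_1:=K$ and $a_{i+1}:=2^{3a_i+11}$.
  The numbers $t_i:=4a_i+16$ satisfy $t_{i+1}\le2^{t_i}$.
  Hence, for large $W$,
  \[
    \log^*\bigl(2^{t_{K+1}}\bigr)\le K+1+\log^*(4K+16)<\log^*W .
  \]
  It follows that $2^{a_{K+1}}\le W^{1/4}$.

  Call a node of $G$ \emph{inner} if it is neither a variable node nor a sink.
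  List the inner nodes in topological order.
  Let $\tau(v)$ be the total degree of the inner nodes before $v$, divided by $2W$.
  Then $\tau(v)\in[0,1)$, and $\tau$ increases along wires between inner nodes.
  An \emph{$i$-cell} is the set of inner nodes with a given value of $\lfloor2^{a_i}\tau(v)\rfloor$.
  Let $F_i$ consist of the wires whose endpoints lie in the same $i$-cell but in different $(i+1)$-cells.
  The partitions into cells refine one another, so the sets $F_i$ are disjoint.

  Fix $i$, delete $F_i$, and merge each $(i+1)$-cell.
  Put $L:=2^{a_i+1}$ and $D:=32L^3$, so that $a_{i+1}=8D$.
  A remaining wire between two merged nodes goes to a strictly later $i$-cell.
  The new graph is therefore acyclic.
  A path in it meets at most $2^{a_i}$ merged nodes, one variable node and one sink of $G$, so its depth is at most $L$.

  The nodes of an $(i+1)$-cell other than its last have total degree at most $2W\cdot2^{-8D}$.
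  Thus every node of the new graph has degree at most $b:=2W\cdot2^{-8D}+W^{2/3}$.
  Since $2L\cdot16^D\le2^{6D}\le2^{a_{K+1}}\le W^{1/4}$, we have
  \[
    2bL\cdot16^D\le2W\cdot2^{-2D}+W^{2/3}\cdot W^{1/4}\le W .
  \]
  This is \eqref{eq:hypothesis}.
  Finally, $\delta=e^{-L}\le e^{-K}$.
\end{proof}

\begin{theorem}[Theorem~\ref{thm:main_informal}, restated formally]
  \label{thm:main}
  Suppose that $f\colon\bits^n\to\bits$ is computed by a circuit of any depth with at most $W$ wires, where $W\ge n$, and that its gates are arbitrary Boolean functions of fan-in at most $\sqrt W$.
  Then $\Lthree(f)\le2^{O(W/\log^*W)}$.
\end{theorem}
\begin{proof}
  Call a node \emph{heavy} if it has more than $\sqrt W$ outgoing wires.
  There are at most $\sqrt W$ heavy nodes.
  Delete their outgoing wires and call the remaining graph $G$.
  Its degree is at most $2\sqrt W\le W^{2/3}$.
  Apply Lemma~\ref{lemma:flatten} with $K:=\lfloor\frac12\log^*W\rfloor$, and choose $i$ with $|F_i|\le W/K$.

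  Let $\alpha$ assign a bit to each heavy node and to each wire of $F_i$.
  We define a Boolean network $N_\alpha$ on $G-F_i$.
  Every gate computes its original function, using the bit from $\alpha$ in place of each missing wire.
  The tests state that each heavy node, and the tail of each wire of $F_i$, has the value that $\alpha$ claims, and that the output is $1$.

  If $N_\alpha$ accepts $x$, then its node values satisfy all gate equations of the original circuit, and so $f(x)=1$.
  If $f(x)=1$, then $N_\alpha$ accepts $x$ when $\alpha$ lists the true values.
  Thus $f=\bigvee_\alpha N_\alpha$.
  Merging nodes as in Lemma~\ref{lemma:flatten} and applying Corollary~\ref{cor:formula} to each $N_\alpha$, we obtain
  \[
    \Lthree(f)\le2^{\sqrt W+W/K}\cdot\sqrt W\cdot2^{16We^{-K}}=2^{O(W/\log^*W)} . \qedhere
  \]
\end{proof}

Taking $W=2s$ gives Theorem~\ref{thm:main_informal}.
Corollary~\ref{cor:lower} follows because $\log^*s\ge\log^*n$.

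\section{Circuits of Unbounded Fan-In} \label{sec:unbounded}

A \emph{literal} is the value of a node or its negation.
An \emph{OR-type} gate computes an OR of literals of distinct nodes, or the negation of such an OR.
This includes AND and OR gates of any fan-in.

\begin{theorem}[Theorem~\ref{thm:unbounded_informal}, restated formally]
  \label{thm:unbounded}
  Suppose that $f\colon\bits^n\to\bits$ is computed by a circuit with $s\ge n$ gates, each of which is OR-type or has fan-in at most two.
  Then $\Lthree(f)\le2^{O(s\log K/K)}$, where $K:=\lfloor\frac12\log^*s\rfloor$.
\end{theorem}

Write $C(x)$ for the vector of the values of all nodes of a circuit $C$ on input $x$.
We will use the following fact to simplify gates.

\begin{fact}
  \label{fact:replace}
  Let $C$ and $C'$ be circuits on the same nodes, and let $\Phi$ be a predicate on vectors of node values.
  Suppose that, on every vector satisfying $\Phi$, each gate has the same function value in $C$ as in $C'$.
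  Then $C(x)$ satisfies $\Phi$ if and only if $C'(x)$ does, and in that case $C(x)=C'(x)$.
\end{fact}
\begin{proof}
  A vector satisfying $\Phi$ solves the gate equations of $C$ if and only if it solves those of $C'$.
  Each of the two systems has a unique solution with inputs $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unbounded}]
  We may assume that $K\ge4$.
  Let $C$ be the given circuit.

  \smallheadline{Narrowing the Gates}
  We run a branching procedure in which some nodes are \emph{declared} to have given values.
  Initially no node is declared.
  Process the OR-type gates one by one.
  For the current gate $g$, repeat the following until $g$ has been replaced.
  \begin{itemize}
    \item
      If a literal of $g$ is declared true, replace $g$ by the constant that this forces.
    \item
      Otherwise, if $g$ has fewer than $K$ undeclared literals, replace $g$ by the gate with just those literals.
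    \item
      Otherwise, take the first $K$ undeclared literals of $g$ and branch.
      In branch (a), declare all of them false.
      In branch (b), record the condition that at least one of them is true, and replace $g$ by the constant that this forces.
  \end{itemize}
  Along any run, (a) is taken at most $(n+s)/K\le2s/K$ times, since it declares $K$ new nodes.
  Branch (b) is taken at most $s$ times.
  Padding runs with (b)'s, we can encode them as distinct strings of length at most $2s$ with at most $2s/K$ (a)'s.
  So there are $2^{O(s\log K/K)}$ runs.

  Each run yields a circuit $C'$ of fan-in at most $K$ and a predicate $\Phi$, the conjunction of its declarations and recorded conditions.
  These satisfy the hypothesis of Fact~\ref{fact:replace}.
  Every vector of node values satisfies $\Phi$ for some run.
  Add the condition that the output is $1$.
  Then $f$ is the OR, over all runs, of the function ``$C'(x)$ satisfies all conditions.''
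  Fix one run.

  A \emph{use} of a node is a gate or condition that reads it.
  There are at most $Ks+Ks+(n+s)+1\le4Ks$ uses in all.
  Hence at most $4K\sqrt s$ nodes have more than $\sqrt s$ uses.
  Guess their values, substitute the guesses in all their uses, and add for each of them the condition that it has the guessed value.
  By Fact~\ref{fact:replace}, this writes our function as an OR of at most $2^{4K\sqrt s}$ functions of the same form.
  Fix one of them, say $f''$, with circuit $C''$.
  Every node now has at most $\sqrt s$ uses, and every gate is still OR-type or of fan-in at most two.

  \smallheadline{Choosing the Scale}
  Form a graph $G$ from $C''$ by adding two kinds of sinks.
  For each condition, add a sink that reads the nodes of that condition.
  For each gate $g$, add a \emph{checker} that reads $g$ and all its predecessors.
  Then $G$ has at most $W:=6Ks$ wires and degree at most $2\sqrt s+K+2\le W^{2/3}$.
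  Let $F_1,\dots,F_K$ be given by Lemma~\ref{lemma:flatten}.
  They contain no wire entering one of the added sinks.

  Give each wire entering a gate a \emph{default value}.
  For an OR-type gate this is the value that makes the literal false, and for any other gate it is $0$.
  For $1\le i\le K$ and a set $\Gamma$ of gates, define a Boolean network $N_{i,\Gamma}$ on $G-F_i$ as follows.
  A gate computes its function in $C''$ with default values in place of the wires of $F_i$, and negates the result if it belongs to $\Gamma$.
  The sink of a condition tests that condition.
  The checker of $g$ tests the gate equation of $g$ in $C''$.
  If $N_{i,\Gamma}$ accepts $x$, then the checkers force its node values to be $C''(x)$, and hence $f''(x)=1$.

  Conversely, suppose that $f''(x)=1$.
  Evaluate each gate on the true values of its predecessors, but with default values on the wires of $F_i$.
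  Let $\Gamma_i$ be the set of gates for which this gives the wrong answer.
  An OR-type gate lies in $\Gamma_i$ only if it has a true literal and all its true literals arrive through $F_i$.
  This holds for at most one $i$.
  Any other gate has at most two incoming wires, so it lies in at most two of the sets $\Gamma_i$.
  Therefore $|\Gamma_i|\le2s/K$ for some $i$.
  By induction in topological order, $N_{i,\Gamma_i}$ has the node values $C''(x)$, and it accepts $x$.

  Thus $f''$ is the OR of the $2^{O(s\log K/K)}$ networks $N_{i,\Gamma}$ with $|\Gamma|\le2s/K$.
  By Lemma~\ref{lemma:flatten} and Corollary~\ref{cor:formula}, each has a depth-3 formula of size at most $\sqrt W\cdot2^{96Ks\,e^{-K}}=2^{O(s/K)}$.
  Multiplying by the numbers of runs, guesses and networks gives the theorem.
\end{proof}

\section{Non-Rigidity of Linear Circuits} \label{sec:rigidity}

In a linear circuit over $\F$, each gate computes a linear combination of two earlier nodes.
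The circuit computes a matrix $M$ if every coordinate of $Mx$ is the value of some node.

\begin{theorem}[Theorem~\ref{thm:rigidity_informal}, restated formally]
  \label{thm:rigidity}
  Let $\F$ be any field, and let $M\in\F^{m\times n}$ be computed by a linear circuit with $s\ge n$ gates.
  Then $M=R+S$, where $\rank R=O(s/\log^*s)$ and every row of $S$ has $O(s\cdot2^{-(\log^*s)/2})$ nonzero entries.
  The implied constants are absolute.
\end{theorem}
\begin{proof}
  Let $W:=2s$.
  Define the heavy nodes, $G$, $K$ and $F_i$ as in the proof of Theorem~\ref{thm:main}.
  Let $\alpha$ be a vector of parameters, one for each heavy node and each wire of $F_i$.
  Use these parameters in place of the missing wires to obtain a network on $G-F_i$, and merge nodes as in Lemma~\ref{lemma:flatten}.
  Every wire function is jointly linear in the view of its tail and in $\alpha$.

  Apply Lemma~\ref{lemma:local}, with $\delta\le e^{-K}$.
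  By item 3, each $y_e$ is linear in $(x,\eta,\alpha)$, and the sets $X_q$ do not depend on $\alpha$.
  Now set $\alpha$ to the true values in the original circuit, and set $\eta$ to the corresponding hint.
  All coordinates of $\alpha$ and $\eta$ become linear forms in $x$.
  There are at most $\sqrt W+W/K+8We^{-K}$ of these forms.

  Each coordinate of $Mx$ is a linear function of $\alpha$ and the view of one node.
  By items 1 and 2, it is a combination of the forms just listed, plus a combination of at most $4We^{-K}$ variables.
  The first parts give the rows of $R$, and the second parts give the rows of $S$.
\end{proof}

Suppose that $m=n$ and $s\le\gamma n\log^*n$.
Then $\rank R=O(\gamma n)$ and $S$ has $o(n^2)$ nonzero entries.
Taking $\gamma$ small in terms of $\epsilon$ proves Theorem~\ref{thm:rigidity_informal}.

\section{Shallow Networks and Convolution} \label{sec:conv}

If a network is shallow to begin with, no wire needs to be deleted, and the saving is polynomial.

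\begin{theorem}
  \label{thm:shallow}
  Let $N$ be a Boolean network of depth at most $d \ge 1$ with at most $W$ variables, at most $W$ wires and degree at most $W^{2/3}$.
  Then $\log\Lthree(N)=O(W^{1-1/(512d^2)})$.
\end{theorem}
\begin{proof}
  If $d>W^{1/12}/2$, the bound is $\Omega(W)$ and holds trivially.
  Otherwise, \eqref{eq:hypothesis} holds with $L=d$, $b=W^{2/3}$ and $D=\lfloor(\log W)/16\rfloor$.
  Then $\delta\le2W^{-1/(512d^2)}$, and Corollary~\ref{cor:formula} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
  Let $q$ be the least power of two with $m:=q^2-1>tn$, so that $m=O(tn)$.
  Let $\omega$ generate the multiplicative group of $\F_{q^2}$.
  Write $P_j(\zeta):=\sum_ix^j_i\zeta^i$ and $Z(\zeta):=\sum_iz_i\zeta^i$.
  Since $m$ is odd, $\sum_{k=0}^{m-1}\omega^{kl}$ equals $1$ if $m$ divides $l$, and $0$ otherwise.
  Hence
  \begin{equation}
    \label{eq:fourier}
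    \CONV_{t,n}=\sum_{k=0}^{m-1}P_1(\omega^k)\cdots P_t(\omega^k)\,Z(\omega^{-k}).
  \end{equation}
  We evaluate this by one step of the fast Fourier transform.
  For a polynomial $P=\sum_{i<m}c_i\zeta^i$,
  \[
    P(\omega^k)=\sum_{a=0}^{q-2}\omega^{ak}\sum_{l=0}^{q}c_{a+(q-1)l}\,\omega^{(q-1)lk},
  \]
  and the inner sum depends only on $a$ and on $k\bmod(q+1)$.
  The same holds with $\omega^{-1}$ in place of $\omega$.

  The network has three layers, and it sends each field element on $O(\log n)$ wires.
  The first layer has a node for each of the $t+1$ polynomials and each $a$, which computes the $q+1$ inner sums.
  The second layer has a node for each residue modulo $q+1$.
  It reads the $(t+1)(q-1)$ inner sums for that residue and adds up the corresponding terms of \eqref{eq:fourier}.
  A final node reads these $q+1$ partial sums and tests that their total is $1$.

  There are at most $W=\Theta(t^2n\log n)$ variables and wires, and the degree is $O(t^{3/2}\sqrt n\log n)$.
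  Let $c:=1/(4\cdot512\cdot9)$.
  For $t\le n^c$ and large $n$, the degree is at most $W^{2/3}$.
  Theorem~\ref{thm:shallow} with $d=3$ bounds $\log\Lthree(\CONV_{t,n})$ by $O(W^{1-4c})=O(n^{1-2c}\log n)=O(n^{1-c})$.
\end{proof}

\section{Concluding Remarks} \label{sec:conclusions}

We have shown that every function with linearly many gates has depth-3 formulas of subexponential size.
A strongly exponential depth-3 lower bound is therefore at least as hard to prove as a superlinear lower bound for general circuits.

The factor $\log^*s$ comes from the exponential gap between the number of layers and the number of blocks in Lemma~\ref{lemma:local}.
Can it be improved to $\log\log s$, matching Valiant's bound for logarithmic depth?

Our clauses have width $o(s)$, whereas Valiant's have width $n^\epsilon$.
Can the width be reduced to $s^{1-\epsilon}$ at every depth?
Golovnev, Kulikov and Williams \cite{GKW21} ask whether every circuit of size $O(n)$ is an OR of $2^{(1-\Omega(1))n}$ CNF formulas of \emph{constant} width.
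Our method does not settle this.

Finally, Theorem~\ref{thm:unbounded} uses the fact that one true literal decides an OR.
Does it extend to parity or majority gates of unbounded fan-in?

\end{document}
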